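\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\Sph{{\mathbb S}}
\newcommand\DD{{\mathbb D}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\wt{\widetilde}
\newcommand\Int{\operatorname{int}}

\begin{document}

\title{Constructing Branched Covers over Cantor Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Hilden and Montesinos, every closed oriented 3-manifold covers the 3-sphere with a link as branching set. Church and Hemmingsen [Duke Math.\ J.\ 27:527--536, 1960] conjectured that the branching set of a branched cover between 3-manifolds is always empty or one-dimensional. We disprove this conjecture. Every closed connected oriented 3-manifold, including the 3-sphere, is a 6-fold cover of the 3-sphere branched over a Cantor set. Suspension yields a branched cover of the 4-sphere by itself with a one-dimensional branching set.
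\end{abstract}

\maketitle

\section{Introduction}

\noindent
The purpose of this paper is to construct branched covers of the 3-sphere whose branching set has dimension zero. We show that every closed connected oriented 3-manifold is a 6-fold cover of $\Sph^3$ branched over a Cantor set. In particular, there is an open finite-to-one map $\Sph^3\to\Sph^3$ which fails to be a local homeomorphism exactly on a Cantor set. This disproves a conjecture of Church~\& Hemmingsen~\cite{CH} from 1960.

Ever since Alexander~\cite{Al} represented all closed oriented PL manifolds as branched covers of spheres, one has tried to simplify the branching set. In dimension~3, three sheets and a link suffice by Hilden~\cite{Hi} and Montesinos~\cite{Mo}. In dimension~4, four sheets and a surface with cusps and nodes suffice by Piergallini~\cite{Pi}. Simplicial versions of these theorems are due to Izmestiev~\& Joswig~\cite{IJ} and Witte~\cite{Wi}. In all these results the branching set has co-dimension two. But the notion of a branched cover, as set up by Fox~\cite{Fo}, does not require the branching set to be a polyhedron, and one may ask how small it can be.

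By a theorem of \v{C}ernavski\u{\i} and V\"ais\"al\"a~\cite{Va}, the branching set of a branched cover between $d$-manifolds has dimension at most $d-2$. For $d\geq5$ it can be smaller. The double suspension of the universal cover of the Poincar\'e sphere is a map $\Sph^5\to\Sph^5$ branched over a circle; see Church~\& Timourian~\cite{CT}. For $d=3$ the conjecture of Church and Hemmingsen says that a non-empty branching set has dimension one; see Heinonen~\cite{He} and Aaltonen~\& Pankka~\cite{AP}. As far as we know, the conjecture has remained open, and no non-empty branching set of co-dimension greater than two was known for $d=4$ either.

The closest earlier examples are due to Heinonen~\& Rickman~\cite{HR}. Their branching sets contain a wild Cantor set, but they also contain circles. In the other direction, Aaltonen~\& Pankka~\cite{AP} proved that the local monodromy groups of a counterexample must be perfect. Hence at least five sheets are needed.

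Our construction uses several classical ideas. Simplifying the preimage of a skeleton by homotopies goes back to Hopf, and to Berstein~\& Edmonds~\cite{BE,Ed} for branched covers. We use the binding ties of Stallings~\cite{St}. The behavior of spin structures under odd ramification was studied by Serre~\cite{Se}. The counting argument in Lemma~\ref{lem:bing} is an adaptation of Bing's shrinking argument~\cite{Bi}.

\subsubsection*{Outline of the paper.}
After fixing notation we introduce \emph{models}. A model is a map $M\to\Sph^3$ which is a PL branched cover outside finitely many balls, each ball having a connected preimage.

Section~\ref{sec:modifying} provides three ways to modify a model. We can divide a ball, cut a branch arc, and move the preimages of the balls off a given 2-complex in~$M$.

The first two operations make the components of the branching set small in~$\Sph^3$. The difficulty is to make their preimages small in~$M$ at the same time. This is done in Section~\ref{sec:constructing}, where the main result, Theorem~\ref{thm:main}, is obtained by passing to a limit.

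\subsection{Basic definitions and notations.}
Throughout, $M$ is a closed connected oriented 3-manifold, and we fix metrics on~$M$ and~$\Sph^3$. Submanifolds are PL. As usual in dimension three, we pass to the smooth category when convenient. Adding a \emph{trivial handle} to a surface in a 3-manifold means taking the connected sum with a standard torus in a small ball. The \emph{dual graph} of a triangulated 3-manifold has a node for each tetrahedron and an edge for each interior triangle.

\subsection{The branched cover.}
A \emph{branched cover} is a continuous open map $f$ with discrete fibers between connected manifolds of the same dimension. Its \emph{branch set} consists of the points where $f$ is not a local homeomorphism. The image of the branch set is the \emph{branching set}.

\subsection{Spin structures.}
Every oriented 3-manifold has a spin structure. We need the following standard facts; see Johnson~\cite{Jo}.
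\begin{enumerate}
\item[(S1)] The circle has two spin structures, one of which bounds. The pullback of the bounding one under a connected $k$-fold covering bounds if and only if $k$ is odd. A compact spin surface has an even number of non-bounding boundary circles.
\item[(S2)] The spin structures on a compact oriented surface $F$ correspond to the quadratic refinements $q$ of the intersection form on $H_1(F;\ZZ/2)$. A simple closed curve $c$ has $q(c)=0$ if and only if its spin structure bounds. Two spin structures which are identified along $\partial F$ differ by a class in $H^1(F,\partial F;\ZZ/2)\cong H_1(F;\ZZ/2)$. If $q(c)=0$, the Dehn twist about $c$ changes the spin structure by~$[c]$. If $F$ is closed, changing the spin structure by $[c]$ changes the Arf invariant by~$q(c)$.
\item[(S3)] An oriented surface in a spin 3-manifold inherits a spin structure, and $q$ vanishes on the boundary of every compressing disk.
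\end{enumerate}
A \emph{spin lift} of an orientation preserving local homeomorphism between spin manifolds is an isomorphism from the pulled back spin structure to the given one.

\subsection{Models.}
A \emph{model} consists of the following data: a PL structure and a spin structure on~$M$, a continuous map $f:M\to\Sph^3$, a non-empty finite family of disjoint 3-balls in~$\Sph^3$, called \emph{blocks}, and finitely many disjoint arcs, called \emph{strands}, which meet the blocks exactly in their end points. The union $Y$ of all blocks and strands is the \emph{support}. We require:
\begin{enumerate}
\item[(M1)] Over the complement of the interiors of the blocks, $f$ is an orientation preserving PL branched cover of degree~6. It is branched exactly along the strands, and the monodromy around each strand is a 5-cycle.
\item[(M2)] For each block $P$, the set $\wt P=f^{-1}(P)$ is a connected 3-manifold with connected boundary $f^{-1}(\partial P)$.
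\item[(M3)] The covering over $\Sph^3\setminus Y$ is equipped with a spin lift.
\end{enumerate}
The values of $f$ in the interior of $\wt P$ play no role. Since $P$ is a ball, any map $\partial\wt P\to\partial P$ extends so that interior points go to interior points.

Each strand $\alpha$ has two \emph{lifts}: an arc $\alpha_5$ along which $f$ has local degree~5, and an arc $\alpha_1$ along which $f$ is unbranched. A strand with both ends on the same block is a \emph{hook}, and a model is \emph{reduced} if all its strands are hooks. By a \emph{component} of a model we mean a component of~$Y$. Its preimage is connected by~(M2).

Let $U$ be an open neighborhood of~$Y$. A model $f'$ \emph{refines $f$ within $U$} if its support lies in~$U$, if $f'=f$ outside $f^{-1}(U)$, and if each component of $U$ has the same preimage under $f$ and~$f'$. All refinements below can be carried out within any given~$U$. One kind of refinement is to precompose $f$ with a homeomorphism of $M$ supported near $f^{-1}(Y)$, transporting the PL and spin structures along with it.

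\section{Modifying Models}\label{sec:modifying}

\subsection{Walls.}
All new strands are produced by the following lemma.

\begin{lem}\label{lem:wall}
Let $F$ be a compact connected oriented surface with non-empty boundary in a spin $3$-manifold, and let $m\in\{5,6\}$. Let $\varphi$ be an orientation preserving $m$-fold covering from a collar of $\partial F$ to a collar of $\partial\DD^2$, with even monodromy and with a spin lift. After adding trivial handles to~$F$, the map $\varphi$ extends to a branched cover $F\to\DD^2$ in which every branch point has a $5$-cycle as monodromy, and the spin lift extends over the unbranched part.
\end{lem}

\begin{proof}
The 5-cycles generate the alternating group~$A_m$. Write the monodromy of $\varphi$ as a product of 5-cycles, and insert enough pairs $\sigma\sigma^{-1}$. This gives a connected branched cover $F'\to\DD^2$ with the given boundary covering and with genus at least that of~$F$. By (S1) the pulled back spin structure extends over the ramification points.

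Add trivial handles to $F$, and identify $F$ with $F'$ relative to the collar. Now $F$ has two spin structures which are identified along the boundary. Their difference is represented by a simple closed curve~$c$, since $F$ is connected. Let $q$ be the quadratic form induced by the 3-manifold. If $q(c)=0$, we correct the identification by the Dehn twist about~$c$ and are done.

Suppose that $q(c)=1$. Let $G\to\Sph^2$ be the 5-fold cyclic cover with three branch points and monodromies $\sigma,\sigma,\sigma^{-2}$. It has genus~2, and its pulled back spin structure is invariant under the deck group~$\ZZ/5$. This is the only invariant spin structure, since $H^1(G;\ZZ/2)^{\ZZ/5}=H^1(\Sph^2;\ZZ/2)=0$. The group $\ZZ/5$ must fix one of the six spin structures of Arf invariant~1. Hence the pulled back structure has Arf invariant~1.

Insert three such branch points into the cover $F'\to\DD^2$, over a small disk. This glues $G$ to $F'$ along five bounding circles. So it replaces $F'$ by its connected sum with a closed spin surface of genus~6 and Arf invariant~1. Add six trivial handles to~$F$; by (S3) they have Arf invariant~0. By (S2) the new difference class is $c+c'$, where $c'$ lies in the new summand and $q(c')=1$. Thus $q(c+c')=0$, and we are in the first case.
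\end{proof}

We always apply Lemma~\ref{lem:wall} to a surface $F\subset M$ and a disk $\Delta\subset\Sph^3$, and then take the product with an interval. This defines $f$ as a map from a thin neighborhood of $F$ to a thin neighborhood of~$\Delta$, branched along short strands which cross~$\Delta$. We call this \emph{filling the wall}~$F$.

Condition (M2) will always be checked in the same way. Suppose that the cover of $\partial P$ is connected over some part of $\partial P$, for instance because that part is a wall with $m=6$. Then $\partial\wt P$ is connected, and hence so is~$\wt P$.

\begin{lem}\label{lem:start}
Models exist.
\end{lem}

\begin{proof}
Choose a spin structure on~$M$, a 2-sphere in $M$ bounding a ball, and an equator of~$\Sph^3$. Map six disjoint disks of the 2-sphere onto one disk of the equator, preserving orientation, and fill the rest of the 2-sphere as a wall. The complement of the thickened equator consists of two blocks.
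\end{proof}

\begin{lem}[Dividing a block]\label{lem:divide}
Let $\Delta$ be a properly embedded disk in a block $P$ which misses the ends of the strands. There is a refinement in which $P$ is replaced by the two components of $P$ minus a thin neighborhood of~$\Delta$, joined by short new strands. The map $f$ is changed only in the interior of~$\wt P$.
\end{lem}

\begin{proof}
The curves $f^{-1}(\partial\Delta)$ divide $\partial\wt P$ into the preimages of the two sides of~$\partial\Delta$. Extend this to a division of $\wt P$ into two sides by a properly embedded surface~$F$. If $F$ is disconnected, some component of $\wt P\setminus F$ is adjacent to two components of~$F$, and we join these by a tube. So we may assume that $F$ is connected. The monodromy of $\partial\Delta$ is a product of 5-cycles, hence even. Fill the wall~$F$.
\end{proof}

\subsection{Cutting a strand.}
A strand can be replaced by clasped hooks, because a 5-cycle is a commutator of even permutations. It is essential that the places of the cut on the two lifts can be chosen independently.

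\begin{prop}\label{prop:cut}
Let $\alpha$ be a strand, and let $x_1\in\alpha_1$ and $x_5\in\alpha_5$ be interior points. There is a refinement in which $\alpha$ is replaced as follows.
\begin{enumerate}
\item[(a)] Each half of $\alpha$, slightly thickened, is added to the block at which it ends. The preimage of that block grows by two arbitrarily thin tubes. They follow $\alpha_1$ up to $x_1$ and $\alpha_5$ up to~$x_5$, and they end in arbitrarily small connected end pieces.
\item[(b)] The new strands are arbitrarily small hooks. Each of their lifts is arbitrarily small and has both ends on one of the end pieces.
\end{enumerate}
\end{prop}

\begin{proof}
After precomposing $f$ with homeomorphisms which slide along the two lifts, we may assume that $f(x_1)=f(x_5)$. Take a small ball $V=\DD^2\times[-1,1]$ around this point, meeting $\alpha$ in its axis. The preimage of $V$ consists of two balls $V_1$ and~$V_5$.

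Let $E\subset V$ be the disk $\DD^2\times\{0\}$ with one trivial handle. It carries curves $a$ and $b$ which meet once and bound disks $\Delta_a$ on the left and $\Delta_b$ on the right of~$E$. Remove from $V$ thin neighborhoods of $\partial V$, $E$, $\Delta_a$, and~$\Delta_b$. Two balls remain, a left one and a right one. We leave $f$ unchanged on $V_1$ and near~$\partial V_5$, and we redefine it on the rest of~$V_5$.

\emph{The cover of $E$.} Let $\wt E\to E$ be the 5-fold covering with monodromy
\[
a\mapsto(1\,2\,3),\qquad b\mapsto(1\,4)(2\,5).
\]
Then $bab^{-1}\mapsto(4\,5\,3)$ and $aba^{-1}\mapsto(2\,4)(3\,5)$. So the commutator is a 5-cycle, and $\wt E$ has genus~3 and one boundary circle. Both $\langle a,bab^{-1}\rangle$ and $\langle b,aba^{-1}\rangle$ act transitively. Hence neither the preimage of $a$ nor the preimage of $b$ disconnects~$\wt E$.

Let $q$ be the quadratic form of the spin structure pulled back to~$\wt E$. The three lifts of $a$ have degrees $3,1,1$. They span a Lagrangian summand $L\subset H_1(\wt E;\ZZ)$, on which $q$ vanishes by (S1) and~(S3). The three lifts of $b$ have degrees $2,2,1$, so their sum $y_1$ satisfies $q(y_1)=1+1+0=0$.

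Up to sign, $y_1$ has intersection numbers $3,1,1$ with the lifts of~$a$. Therefore $L$ has a basis $u_1,u_2,u_3$ with $u_1\cdot y_1=1$ and $u_2\cdot y_1=u_3\cdot y_1=0$. Complete this to a symplectic basis $u_1,u_2,u_3,y_1,y_2,y_3$. Replacing $y_i$ by $y_i+u_i$ if necessary ($i=2,3$), we achieve that $q$ vanishes on the whole basis.

Every symplectic automorphism is induced by a homeomorphism fixing the boundary. So we can identify $\wt E$ with the middle disk of $V_5$ with three trivial handles, in such a way that the $u_i$ vanish in the homology of the left side and the $y_i$ in that of the right side. By (S3) this identification respects the spin structures. We use it to define $f$ near~$\wt E$. The spin lift extends because $\partial\wt E$ is connected.

\emph{The two walls.} The preimage of $a$ is null-homologous in the left side of~$\wt E$, so it bounds an oriented surface there. Discard its closed components. Join the others by tubes parallel to~$\wt E$; this is possible compatibly with the orientations because the preimage of $a$ does not disconnect~$\wt E$. Fill the resulting surface as a wall over~$\Delta_a$, with $m=5$. Do the same for $b$ on the right.

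Now the left and the right ball each have one connected preimage piece in $V_1$ and one in~$V_5$. These are the end pieces. Join each of the two balls to the block on its side by a thin neighborhood of the remaining part of~$\alpha$. The new strands cross $\Delta_a$ or~$\Delta_b$, so they are hooks as in~(b).
\end{proof}

Cutting all strands of a model yields a reduced model.

\subsection{Avoiding a 2-complex.}
Let $P$ be a block. Call a triangulation of $\wt P$ \emph{generic} if the lifts of the ends of strands lie in the interiors of triangles, and $f$ is injective on the 1-skeleton of $\partial\wt P$ except for finitely many double points. A small isotopy makes any triangulation generic.

Given a generic triangulation and a spanning tree $T$ of its dual graph, let $X$ be the union of the closed interior triangles not crossed by~$T$. Then
\[
B=\wt P\setminus(X\cup\partial\wt P)
\]
is an open ball.

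\begin{prop}\label{prop:avoid}
There is a refinement which changes $f$ only in the interior of $\wt P$ and replaces $P$ by blocks $P_1,\dots,P_k\subset\Int P$ and new strands, with the following properties.
\begin{enumerate}
\item[(a)] Each $\wt P_i$ lies in~$B$.
\item[(b)] Each strand which ended on $\partial P$ is prolonged to one of the~$P_i$. The lifts of the prolongation lie in~$B$, except for their initial points.
\item[(c)] The lifts of every other new strand $\alpha$ lie in~$B$, except that $\alpha_1$ may cross $X$ once, in the interior of a triangle.
\end{enumerate}
\end{prop}

\begin{proof}
We construct a continuous map $g:\wt P\to P$ and improve it over the skeleta of a triangulation of~$P$.

\smallskip
\emph{Step 1: the map near $X$.}
On a collar of $\partial\wt P$ let $g$ be the product of $f|_{\partial\wt P}$ with an interval. Trivialize the tangent bundles of $\wt P$ and $P$ compatibly with the spin structures. The differential of $g$ gives a map $X\cap\partial\wt P\to\mathrm{GL}_3^+(\mathbb R)$. The spin lift lifts it to the universal cover of $\mathrm{GL}_3^+(\mathbb R)$, where it extends over the 2-complex~$X$.

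We use the relative immersion theorem~\cite{EM}: near a subpolyhedron of positive co-dimension, a formal immersion which is an actual immersion near a closed subset is homotopic, relative to that subset, to an actual immersion. After shrinking the collar, it extends $g$ to an orientation preserving immersion of a neighborhood of~$X$, sending interior points to $\Int P$. The spin lift extends along with it.

Perturb $g$ relative to $\partial\wt P$ so that it is PL and in general position on~$X$. Triangulate $P$ so that $g|_X$ is simplicial on a subdivision of~$X$, and so that the ends of the strands lie in the interiors of triangles. By general position, each triangle of $P$ has at most one lift in~$X$, each edge at most two, and each vertex at most three. After starring all tetrahedra, each tetrahedron has an interior triangle which is not contained in~$g(X)$. Let $\Gamma$ be the 1-skeleton, and put $W=\Int P\setminus\Gamma$.

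Extend $g$ continuously over $\wt P$ with $g^{-1}(\partial P)=\partial\wt P$. It has degree~6. All further homotopies have compact support in~$B$.

\smallskip
\emph{Step 2: vertices and edges.}
Make $g$ transverse to the interior vertices. The preimages in $X$ are positive, and there are at most three over each vertex. Cancel preimages of opposite sign in $B$ by Hopf's argument~\cite{Ep}. This is possible since $B$ is connected and $\Int P$ minus finitely many points is simply connected. Now every vertex has exactly six preimages, and at each of them $g$ is an orientation preserving local homeomorphism.

Make $g$ transverse to the interior edges. For orientation reasons, the preimage of such an edge $e$ consists of circles in $B$ and of six arcs, each joining preimages of the two different ends of~$e$. At most two of the arcs lie in~$X$. We call the other components \emph{free}; they lie in $B$ except possibly for their end points.

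The group $\pi_1(W)$ is generated by finitely many meridians of interior edges, each with a tail to the base point. For each generator, push a small ball of $B$ along the tail and across the edge. This creates a new circle in $g^{-1}(\Gamma)$ whose meridian maps to that generator. Thus we may assume that
\begin{equation}\label{equ:onto}
g_*:\pi_1\big(B\setminus g^{-1}(\Gamma)\big)\to\pi_1(W)\quad\text{is surjective.}
\end{equation}

This makes the following \emph{tangle move} available. Take two free components over the same edge~$e$. By~\eqref{equ:onto} they can be joined by an arc $\beta$ in $B\setminus g^{-1}(\Gamma)$ whose image is homotopic in~$W$, relative to its ends, into a thin tube $\DD^2\times e$. After a homotopy which does not cross~$\Gamma$, the map $g$ sends a ball containing $\beta$ and a short piece of each of the two components into this tube.

Inside the ball we may replace the two pieces by any oriented tangle with the same oriented end points. Indeed, the angular coordinate of $\DD^2$ defines a class in the first cohomology of the four times punctured boundary sphere. This class is determined by its values on the four meridians, so it extends over the complement of the new tangle as the linking number. Property~\eqref{equ:onto} persists, since loops can be pushed off~$\beta$.

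Use tangle moves to band each circle to a free arc. Straightening $g$ along the arcs, we obtain that $g$ is a 6-fold covering over a neighborhood of~$\Gamma$.

\smallskip
\emph{Step 3: parity and spin.}
The monodromy around each triangle of $\partial P$ is even. So we can number the preimages of all vertices in such a way that each edge of $\partial P$ induces an even permutation. If an interior edge induces an odd permutation, band two of its free lifts together by a tangle move. Now the covering over $\Gamma$ has even monodromy.

The spin lift is already given on $X$ and along $\partial\wt P$. Choose it arbitrarily at the remaining preimages of vertices. For each lift of an edge there is an obstruction in $\ZZ/2$ to extending it, and this vanishes for lifts in $X\cup\partial\wt P$. Let $\delta(e)$ be the sum of the obstructions over the six lifts of~$e$.

We claim that $\delta$ is a cocycle. Let $\tau$ be an interior triangle, and make $g$ transverse to it. The preimage of~$\tau$, minus a neighborhood of $g^{-1}(\Gamma)$, is a compact oriented surface in~$M$. By (S1), an even number of its boundary circles are non-bounding for the spin structure of~$M$. For the pulled back spin structure, the non-bounding circles are those of even degree. Their number is even as well, since the monodromy is even. So the two structures disagree on an even number of circles, that is, $\delta(\partial\tau)=0$.

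The cocycle $\delta$ vanishes on~$\partial P$, and $H^1(P,\partial P;\ZZ/2)=0$. Hence $\delta$ is the coboundary of a set of interior vertices. Over each of these, change the spin lift at one preimage outside~$X$. Afterwards each edge has an even number of obstructed lifts, and all of them are free.

Pair them up, and insert a full twist into each pair by a tangle move. The framings induced by $g$ are Seifert framings of the tangle. Since the linking number of the two arcs changes by one, the framing of each arc changes by one. This removes both obstructions and leaves the permutation unchanged. Now the spin lift extends over a neighborhood of $g^{-1}(\Gamma)$.

\smallskip
\emph{Step 4: triangles.}
Make $g$ transverse to all interior triangles. For such a triangle~$\tau$, let $F_\tau$ be its preimage, minus a neighborhood of $g^{-1}(\Gamma)$ and minus the lift of $\tau$ in~$X$, if there is one. This is a compact surface in~$B$. Its boundary covers a circle with degree 5 or~6, with even monodromy and with a spin lift.

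We make all $F_\tau$ connected. Suppose that $F_\tau$ has two components. By~\eqref{equ:onto} they are joined by an arc $\beta$ in $B\setminus g^{-1}(\Gamma)$ whose image is homotopic in $W$ into~$\tau$. The space $W$ retracts to the dual graph of~$P$, and the triangles correspond to the midpoints of its edges. A null-homotopic path in a graph backtracks. So some subarc of $\beta$ leaves a surface $F_{\tau'}$ and returns to it from the same side, meeting none of the surfaces in between.

A homotopy of $g$ near this subarc adds a tube to $F_{\tau'}$ along it. The number of components does not increase for any of the surfaces, and $\beta$ can be rerouted along the tube so that it has fewer crossings. After finitely many steps the two given components are joined. Repeating this, we make every $F_\tau$ connected.

Finally fill all the walls~$F_\tau$. Together with $g$ near $g^{-1}(\Gamma)\cup X\cup\partial\wt P$, this defines the new map over a regular neighborhood of the 2-skeleton of~$P$. What remains of the tetrahedra are the new blocks. Each of them has a wall with $m=6$, so (M2) holds.

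Their preimages miss~$X$, since $X$ is mapped into the 2-skeleton. The old strands are prolonged across the collar of~$\partial P$. Every other new strand crosses one triangle~$\tau$. If $\tau$ has a lift in~$X$, then the strand's unbranched lift crosses it once, and otherwise both lifts miss~$X$. This proves (a), (b), and~(c).
\end{proof}

\section{Constructing Covers Branched over Cantor Sets}\label{sec:constructing}

\noindent
Proposition~\ref{prop:avoid} lets us contract the preimages of all new blocks towards a point. The price is that the lifts of some strands become long. We now show that cutting these strands at the right places makes progress.

\subsection{Chains.}
Fix two disjoint closed sets $A_0,A_1\subset M$. Let $\Pi$ be a component of a reduced model, and let $P$ be its block. A \emph{chain} for $\Pi$ is a decomposition
\[
\wt P=C_1\cup\dots\cup C_r
\]
into connected 3-manifolds, the \emph{segments}. Consecutive segments meet in a disk, other pairs are disjoint, and each lift of a hook has both ends on a single segment. We count such a lift as part of that segment.

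A chain is \emph{shaded} if each segment is declared light or dark, subject to two conditions. Light segments miss $A_0\cup A_1$, and each maximal run of dark segments misses $A_0$ or misses~$A_1$. If there is at most one dark run, then $f^{-1}(\Pi)$ misses $A_0$ or~$A_1$.

\begin{lem}\label{lem:bing}
There is a reduced refinement, changing the model only near~$\Pi$, in which every component replacing $\Pi$ has a shaded chain. If $\Pi$ has a shaded chain with $n\geq2$ dark runs, then the new chains can be chosen with at most $n-1$ dark runs.
\end{lem}

\begin{proof}
Suppose first that a shaded chain with $n\geq 2$ dark runs is given. We may assume that its first and last segments are dark. We call the first and the last dark run \emph{extreme}. Choose a segment $C_s$ in the middle dark run if $n$ is odd, and in the middle light run if $n$ is even.

Triangulate $\wt P$ with the segments as subcomplexes. Make the triangulation generic by an isotopy so small that the shading stays valid. Choose a spanning tree $T$ of the dual graph which contains a spanning tree of each segment, and root it at a tetrahedron of~$C_s$. If no chain is given, take any generic triangulation and any rooted spanning tree. Let $X$ and $B$ be as in Proposition~\ref{prop:avoid}.

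\emph{Radii.}
Cutting $\wt P$ open along $X$ gives a closed ball with interior~$B$. We give it a cone structure. Cone the root tetrahedron from its barycenter. Every other tetrahedron is entered from its parent through a triangle. Fill it with the line segments parallel to the one from the barycenter of that triangle to the opposite vertex. These line segments fit together to form the \emph{radii} of the cone.

Each radius follows a path in $T$ starting at the root. If a chain is given, the index of the segment containing the radius therefore moves monotonically away from~$s$. Let $O$ be a small ball around the cone point.

\emph{Contraction.}
Apply Proposition~\ref{prop:avoid}. Call a strand \emph{long} if it is a prolonged hook of $\Pi$ or if one of its lifts crosses~$X$. After a small isotopy, the lifts are radial near the finitely many points where they meet $X\cup\partial\wt P$. Apart from these short radial pieces, the preimages of the new blocks and the parts of the lifts inside $\wt P$ form a compact subset of~$B$. Move this set into $O$ by a radial homeomorphism which fixes $X\cup\partial\wt P$.

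Now each lift of a strand either lies in $O$ or makes a single excursion from~$O$. In the latter case the strand is long. The lift runs out along a radius, crosses $X$ or follows a lift of an old hook, and returns along a radius. If a chain is given, its segment index moves monotonically away from $s$ and then monotonically back. In particular it visits at most one extreme run, and it does so only once.

By Lemma~\ref{lem:divide} we divide the new blocks until each of them carries at most one end of a long strand. The lifts of the strands created in this way lie in~$O$.

\emph{Cutting.}
We cut all strands by Proposition~\ref{prop:cut}. A lift contained in $O$ is cut anywhere. Any other lift is cut at its outermost point, with the following exception. Orient each long strand~$\alpha$.
\begin{itemize}
\item If $\alpha_1$ visits an extreme run, cut it just \emph{after} it has left that run.
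\item If $\alpha_5$ visits an extreme run, cut it just \emph{before} it enters that run.
\end{itemize}
In both cases the cut point lies in a light segment. The result is a reduced model.

The preimage of a new component consists of a connected central part in~$O$ and at most two thin tubes. The tubes follow parts of the two lifts of one long strand. Subdividing them by cross sections gives a chain, where the end pieces and their hooks are added to the last segments of the tubes.

For the first assertion, let $O$ and all segments be small compared with the distance between $A_0$ and~$A_1$. Declare a segment dark if it meets $A_0\cup A_1$.

For the second assertion, subdivide so that each new segment lies in a small neighborhood of one old segment, and give it the shade of that segment. This is a valid shading, because $A_0$ and $A_1$ are closed.

It remains to count. Put $b=\lceil n/2\rceil$. From $C_s$ to either end of the old chain there are $b$ dark runs, the middle one included if $n$ is odd. A tube which includes a visit to an extreme run passes through $b$ dark runs, and any other tube passes through at most $b-1$. By the choice of the cut points, the visit of $\alpha_1$ goes to the block at the initial point of~$\alpha$, and the visit of $\alpha_5$ goes to the block at its terminal point. So at most one of the two tubes of a new component includes such a visit.

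If $n$ is even, the new chain has at most $b+(b-1)=n-1$ dark runs. If $n$ is odd, the two tubes share the middle run, and there are at most $b+(b-1)-1=n-1$ dark runs.
\end{proof}

\begin{prop}\label{prop:small}
Given a model, a neighborhood $U$ of its support, and $\varepsilon>0$, there is a refinement within $U$ such that all its components and their preimages have diameter less than~$\varepsilon$. Each old component is replaced by at least two new ones.
\end{prop}

\begin{proof}
Cut all strands, so that the remaining strands are very small hooks. Identify each block with a cube, and divide it along a fine grid by Lemma~\ref{lem:divide}. Now all blocks and all strands are very small. Cut all strands once more. We obtain a reduced model whose components have diameter less than~$\varepsilon$, with at least two for each old component.

Cover $M$ by finitely many closed sets of diameter less than $\varepsilon/3$, and let $A_0,A_1$ be two disjoint members of the cover. Apply Lemma~\ref{lem:bing} to each component to obtain shaded chains. Then apply it repeatedly until every chain has at most one dark run. Now the preimage of each component misses $A_0$ or~$A_1$.

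This property, and the bound on the diameters in~$\Sph^3$, persist under refinements within sufficiently small neighborhoods. So we can treat all disjoint pairs of the cover one after the other. In the end no preimage of a component meets two disjoint members of the cover. Hence each has diameter less than~$\varepsilon$.
\end{proof}

\subsection{Passing to the limit.}
By Lemma~\ref{lem:start} and Proposition~\ref{prop:small} there are models $f_1,f_2,\dots$ and compact regular neighborhoods $N_k$ of their supports with the following properties.
\begin{enumerate}
\item[(I)] The model $f_{k+1}$ refines $f_k$ within $\Int N_k$, and $N_{k+1}\subset\Int N_k$.
\item[(II)] Each component $N$ of $N_k$ and its preimage $\wt N=f_k^{-1}(N)$ have diameter less than~$1/k$.
\item[(III)] Each component of $N_k$ contains at least two components of~$N_{k+1}$.
\end{enumerate}
Each $\wt N$ is connected by~(M2). Put $\wt N_k=f_k^{-1}(N_k)$, and let
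\[
C=\bigcap_k N_k,\qquad \wt C=\bigcap_k\wt N_k.
\]
By (II) and (III), both are Cantor sets.

For $l\geq k$ we have $f_l=f_k$ outside~$\wt N_k$, and $f_l^{-1}(N)=\wt N$ for each component $N$ of~$N_k$. By (II) the maps $f_k$ converge uniformly to a continuous map $f:M\to\Sph^3$. Over $\Sph^3\setminus N_k$ it coincides with~$f_k$. Hence $f^{-1}(C)=\wt C$, and $f$ is a 6-fold covering over $\Sph^3\setminus C$.

The points of $C$ and the points of $\wt C$ both correspond to the nested sequences of components of the~$N_k$. So $f$ maps $\wt C$ homeomorphically onto~$C$. In particular $f$ is surjective, and each fiber has at most six points.

Let $x\in\wt C$. The sets $\wt N$ containing $x$ form a neighborhood basis at~$x$, and $f^{-1}(\Int N)\subset\wt N$. Thus $f(\wt N)$ contains the neighborhood $\Int N$ of~$f(x)$, so $f$ is open at~$x$. Moreover, each point of $\Int N\setminus C$ has six preimages in~$\wt N$, so $f$ is not a local homeomorphism at~$x$. This completes the proof of the main result.

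\begin{thm}\label{thm:main}
For every closed connected oriented $3$-manifold $M$ there is a branched cover $f:M\to\Sph^3$ of degree $6$ whose branching set is a Cantor set~$C$. The branch set of $f$ is $f^{-1}(C)$, and $f$ maps it homeomorphically onto~$C$. In particular, the conjecture of Church and Hemmingsen is false.
\end{thm}

Taking $M=\Sph^3$ and suspending repeatedly, we obtain the following.

\begin{cor}
For every $d\geq3$ there is a branched cover $\Sph^d\to\Sph^d$ of degree $6$ whose branch set and branching set have dimension $d-3$.
\end{cor}

\begin{rem}
The conditions on parity and spin in the construction cannot be avoided. Removing a Cantor set from a 3-manifold does not change $H^1(\,\cdot\,;\ZZ/2)$. Hence any cover as in Theorem~\ref{thm:main} has even monodromy, and the pulled back spin structure extends over~$M$. By~\cite{AP} the number of sheets cannot be less than five. We do not know whether five sheets suffice.
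\end{rem}

\end{document}
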